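\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[centering,margin=1.2in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\defterm}[1]{\textbf{\emph{#1}}}
\newcommand{\g}{\mathfrak g}
\newcommand{\fsl}{\mathfrak{sl}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\Pc}{\mathcal P}
\newcommand{\Cc}{\mathcal C}
\newcommand{\Kc}{\mathcal K}
\newcommand{\Bc}{\mathcal B}
\newcommand{\Tc}{\mathcal T}
\newcommand{\ot}{\otimes}
\newcommand{\la}{\lambda}
\newcommand{\om}{\omega}
\newcommand{\eps}{\varepsilon}
\newcommand{\sq}{\mathsf q}
\DeclareMathOperator{\Hom}{Hom}
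\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\pr}{pr}

\begin{document}

\title[Turaev--Viro invariants of cusped 3-manifolds]{Turaev--Viro invariants of cusped 3-manifolds\\ at generic $q$ in arbitrary rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Turaev--Viro state sum of $U_q(\g)$ on 3-manifolds with torus boundary, for an arbitrary simple Lie algebra $\g$ and a formal variable $q$. This sum diverges. We prove that in the presence of an angle structure the divergence comes entirely from boundary-parallel tori, and that dividing these out leaves a power series with integer coefficients. For each $\g$ we thus obtain a non-zero topological invariant of cusped hyperbolic 3-manifolds, extending to arbitrary rank the $\fsl_2$ construction of Frohman and Kania-Bartoszynska. The proof rests on a localization theorem for quantum $6j$-symbols, which we establish without a formula for them.
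\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

In this paper we construct Turaev--Viro invariants of cusped hyperbolic 3-manifolds from the finite-dimensional representations of $U_q(\g)$, where $\g$ is any simple Lie algebra and $q$ is a formal variable. The state sum of \cite{TV92,BW96} colors the edges of a triangulation by simple objects, and contracts the $6j$-symbols of its tetrahedra. At a root of unity one works with finitely many colors. For generic $q$ every dominant weight occurs, and the problem is to decide whether the resulting infinite sum has a meaning.

Let us recall what is known. Frohman and Kania-Bartoszynska \cite{FKB08} treated $\g=\fsl_2$ with real $0<q<1$. They showed that on an efficient ideal triangulation the sum converges once the surfaces parallel to the boundary are factored out. Garoufalidis and van der Veen \cite{GV20} identified the outcome with the 3D index of Dimofte, Gaiotto and Gukov \cite{DGG13}, which is a topological invariant of cusped hyperbolic manifolds by \cite{Gar16,GHRS15}. An analogue for the modular double of $U_q(\fsl_2)$ was recently given in \cite{LMSWY26}. In higher rank, Dimofte, Gabella and Goncharov \cite{DGaG16} build partition functions for $\mathrm{PGL}_K$ by cutting tetrahedra into octahedra and using the rank one building blocks; their construction does not involve the $6j$-symbols of $U_q(\fsl_K)$. We know of no convergence theorem for the Turaev--Viro sum of a cusped manifold in rank two or more.

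Three difficulties arise there. The rank one arguments rely on Racah's single-sum formula, and nothing comparable is available. The triangles carry multiplicity spaces of unbounded dimension. Finally, the terms of the state sum need not stabilize as boundary tori are added, as we shall see already for $\fsl_3$. The rest of this introduction states our results and explains how these difficulties are met.

\subsection{Colored decompositions and their state sums}
Let $P$, $P_+$ and $Q$ be the weight lattice, the dominant weights and the root lattice of $\g$. We write $\om_i$ for the fundamental weights, and $\la^*=-w_0\la$. Let $M$ be the interior of a compact connected oriented 3-manifold whose boundary is a non-empty union of tori. Denote by $\Kc$ its set of cusps, and by $\widehat M=M\cup\Kc$ its end compactification.

An \defterm{ideal cell decomposition} $\Pc$ presents $\widehat M$ as a finite union of polyhedral balls glued in pairs along their faces, with vertex set $\Kc$. A \defterm{subdivision} of $\Pc$ is obtained by a sequence of two moves: splitting a face along a diagonal, and splitting a cell along a new face bounded by existing edges.

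\begin{defn}
The decomposition $\Pc$ is \defterm{angled} if its cells can be realized as convex ideal polyhedra in $\mathbb H^3$ so that the dihedral angles around each edge sum to $2\pi$. The face gluings are not required to be isometries.
\end{defn}

For a triangulation this means that there is a strict angle structure. The canonical decomposition of a cusped hyperbolic manifold, due to Epstein and Penner \cite{EP88}, is angled.

A \defterm{coloring} $\la$ assigns a dominant weight $\la_{uv}$ to each oriented edge $uv$, with $\la_{vu}=\la_{uv}^*$. It has a Turaev--Viro weight $w(\la)$, whose definition we recall in Section~\ref{sec:cells}. If $w(\la)\neq0$, then $\la$ is a cocycle modulo $Q$, and so has a class $[\la]\in H^1(\widehat M;P/Q)$. Colorings form a free commutative monoid, whose ring we denote by $\Z[x]$. For a class $\alpha$ we set
\[
Z_\alpha(\Pc)=\sum_{[\la]=\alpha}w(\la)\,x^\la .
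\]
The state sum would be the value of this series at $x=1$.

\subsection{Dividing out the boundary tori}
Label the torus around each cusp $p$ by a dominant weight $\mu_p$. These tori induce the coloring $\partial\mu$ which takes the value $\mu_p+\mu_{p'}^*$ on every edge from $p$ to $p'$. Writing $\om_{p,i}$ for the generators of $P_+^\Kc$, we have
\[
\sum_{\mu\in P_+^\Kc}x^{\partial\mu}=\prod_{p,i}\big(1-x^{\partial\om_{p,i}}\big)^{-1}.
\]
Our main result says that this series accounts for the whole divergence.

\begin{theorem}\label{thm:main}
Let $\g$ be a simple Lie algebra, $\Pc$ an angled decomposition of $M$, and $\alpha\in H^1(\widehat M;P/Q)$.
\begin{enumerate}
\item Every $w(\la)$ lies in $\Z[[q]]$, and the coefficient of each power of $q$ in
\[
N_\alpha(\Pc)=\prod_{p,i}\big(1-x^{\partial\om_{p,i}}\big)\cdot Z_\alpha(\Pc)
\]
is a polynomial in $x$.
\item The series $I_\g(\Pc,\alpha)=N_\alpha(\Pc)|_{x=1}\in\Z[[q]]$ has constant term $1$ if $\alpha=0$, and $0$ otherwise.
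\end{enumerate}
\end{theorem}

\begin{theorem}\label{thm:inv}
The series $I_\g$ has the following properties.
\begin{enumerate}
\item It takes the same value on any two angled decompositions which subdivide a common ideal cell decomposition. In particular, it is invariant under 2--3 moves between triangulations with strict angle structures.
\item Its value $I_\g(M,\alpha)$ on the Epstein--Penner decomposition is a topological invariant of a cusped hyperbolic manifold $M$ with a class $\alpha$.
\item If $\Tc$ is a triangulation with a strict angle structure, then $I_{\fsl_2}(\Tc,0)$ is the 3D index of $\Tc$ at the trivial peripheral class, in the variable $q^2$.
\end{enumerate}
\end{theorem}

\begin{remark}
Part (3) is essentially the result of \cite{FKB08,GV20}. We include the short computation in order to fix normalizations.
\end{remark}

\subsection{Corner weights and localization}
A boundary torus meets each triangle in arcs cutting off its corners. Adding such an arc defines a \emph{shift} between multiplicity spaces. We construct a basis of these spaces on which the shifts act freely, so that a basis vector consists of three \emph{corner weights} and an indivisible \emph{core}.

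The heart of the paper is Theorem~\ref{thm:loc}. It says that, to any fixed order in $q$, a $6j$-symbol normalized by positive angles is supported on basis vectors whose cores are bounded and whose corner weights nearly agree at each vertex. Moreover, its coefficients stabilize under shifts. Theorem~\ref{thm:main} follows by gluing.

Several ingredients come from elsewhere. We use Kashiwara's crystal lattices \cite{Kas91} as a source of norms. The passage from angles to convergence follows the pattern of \cite{Gar16,GHRS15}. The proof of Theorem~\ref{thm:loc} is a quantitative version of an argument with Littelmann paths \cite{Lit95} and their growth diagrams \cite{vL98}. In rank one, stabilization under shifts is familiar from the tails of spin networks \cite{Arm13,Haj16}. The shifts themselves play the role of multiplication by the edge coordinates on triples of decorated flags \cite{FG06}, whose quantum versions for $\fsl_2$ are inverted in \cite{JLSS21}.

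\subsection{Outlook}
We list what we do not prove.
\begin{itemize}
\item As in \cite{GHRS15}, topological invariance comes from the canonical decomposition. We do not show that two arbitrary angled decompositions of $M$ give the same series.
\item Our convergence is $q$-adic, and we make no claim for numerical values of $q$.
\item We do not insert peripheral curves or other links. We expect $I_{\fsl_K}$ to agree with the index arising from \cite{DGaG16}, but check this only for $K=2$.
\end{itemize}

\subsection*{Outline}
Section~\ref{sec:networks} sets up norms on representations and defines the state sum. In Section~\ref{sec:shifts} we study shifts and construct the basis. Section~\ref{sec:tet} proves the localization theorem, and Section~\ref{sec:gluing} deduces convergence and invariance. Section~\ref{sec:examples} treats the examples $\fsl_2$ and $\fsl_3$.

\section{Spin networks over a valued field}\label{sec:networks}

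We work over $\Bbbk=\R((q^{1/D}))$, where $D$ is even and sufficiently divisible. It carries the $q$-adic absolute value, with $|q|<1$, and is ordered by the sign of the lowest coefficient. The absolute value of a sum of non-negative elements is the maximum of their absolute values, and a sum of squares is a square.

A \defterm{Euclidean space} is a finite-dimensional $\Bbbk$-vector space with a symmetric bilinear form admitting an orthonormal basis. Its norm $\|v\|=|(v,v)|^{1/2}$ is the largest absolute value of a coordinate in such a basis. Subspaces and tensor products are again Euclidean, orthogonal projections have norm at most one, and a map $\Phi$ has the same norm as its adjoint $\Phi^\dagger$. We write $v=O(q^C)$ for $\|v\|\le|q|^C$. Since the norm is ultrametric, errors of this form do not accumulate. The \defterm{reduction} of a Euclidean space is its closed unit ball modulo its open unit ball, and $\equiv$ denotes equality in the reduction.

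\subsection{Quantum groups and crystal lattices}
Normalize the form on $P$ so that short roots have square length $2$. Put $\rho=\sum\om_i$, $q_i=q^{(\alpha_i,\alpha_i)/2}$ and $\la(i)=\langle\la,\alpha_i^\vee\rangle$. We use the coproduct
\[
\Delta(E_i)=E_i\ot K_i^{-1}+1\ot E_i,\qquad \Delta(F_i)=F_i\ot1+K_i\ot F_i,
\]
and write $U_i$ for the subalgebra generated by $E_i,F_i,K_i^{\pm1}$.

Let $\Cc$ be the category of type one $U_q(\g)$-modules on Euclidean spaces in which the $K_i$ are self-adjoint and $F_i^\dagger=q_i^{-1}K_iE_i$. It is closed under tensor products. Its simple objects are the modules $V_\la$, with highest vector $v_\la$ satisfying $(v_\la,v_\la)=1$. We denote by $\iota\colon V_{\la+\mu}\to V_\la\ot V_\mu$ the isometry sending $v_{\la+\mu}$ to $v_\la\ot v_\mu$, and by $W(\eta)$ a weight space of $W$.

We need the following results of \cite{Kas91}. The unit ball of $V_\la$ is the crystal lattice, and the crystal $B(\la)$ is an orthonormal basis of its reduction. The same holds for tensor products, where $\tilde f_i$ acts on the first factor of $y\ot y'$ exactly when $\varphi_i(y)>\eps_i(y')$. The lattice is generated from $v_\la$ by the $\tilde f_i$, and is compatible with the decomposition into $i$-strings. In particular:
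\begin{itemize}
\item[(K1)] If $u$ is a weight vector with $E_ju=0$, then $\|F_j^{(k)}u\|\le\|u\|$.
\item[(K2)] For $\zeta\ne\la$, the unit ball of $V_\la(\zeta)$ is spanned over the valuation ring by vectors $F_j^{(k)}u$ with $k\ge1$, $E_ju=0$ and $\|u\|\le1$.
\end{itemize}

An intertwiner $\Phi\colon V_\nu\to V_\la\ot W$ satisfies $\|\Phi\|=\|\Phi v_\nu\|$, since $\Phi^\dagger\Phi$ is a scalar. Its \defterm{leading coefficient} $\langle\Phi\rangle$ is defined by $\Phi v_\nu=v_\la\ot\langle\Phi\rangle+\cdots$, where the other terms have first factor of lower weight. As in \cite{PRV67}, this gives an isomorphism
\begin{equation}\label{eq:PRV}
\Hom(V_\nu,V_\la\ot W)\cong\{y\in W(\nu-\la): E_i^{\la(i)+1}y=0\text{ for all }i\},
\end{equation}
because $V_\la^*$ is generated under the $E_i$ by its lowest vector, subject to the relations $E_i^{\la(i)+1}=0$.

The category $\Cc$ is spherical with pivotal element $K_{-2\rho}$. We give each dual module the form for which coevaluations are adjoint to evaluations. The dimension of $V_\la$ is
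\[
d(\la)=q^{-2(\rho,\la)}\delta(\la),\qquad \delta(\la)=\prod_{\beta>0}\frac{1-q^{2(\la+\rho,\beta)}}{1-q^{2(\rho,\beta)}}\equiv1,
\]
the product being over positive roots. Hence for $k,n\ge0$,
\begin{equation}\label{eq:delta}
\delta(\la+k\om_i)/\delta(\la)=1+O(q^{n+1})\qquad\text{if }\la(i)\ge n.
\end{equation}

\subsection{Polygons, cells and cutting}\label{sec:cells}
A \defterm{colored polygon} has at least three vertices, and a simple object $X_{uv}$ of highest weight $\la_{uv}$ on each oriented side, with $X_{vu}=X_{uv}^*$. Number the vertices $0,\dots,l$ cyclically, and put
\[
H=\Hom(\mathbf 1,X_{01}\ot X_{12}\ot\cdots\ot X_{l0}).
\]
Rotating the numbering, or reversing it by taking adjoints, induces an isometry. We use these to regard the Euclidean space $H$ as depending only on the colored polygon. Bending down the last leg and multiplying by $d(\la_{0l})^{1/2}$ turns $h\in H$ into an intertwiner
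\[
\Phi_h\colon X_{0l}\to X_{01}\ot\cdots\ot X_{l-1,l},\qquad \Phi_h^\dagger\Phi_{h'}=(h,h').
\]

Suppose the polygon is triangulated, with colored diagonals, and let $h=(h_\Delta)$ consist of a vector for each triangle. We denote by $g(h)\in H$ their contraction along the diagonals, multiplied by a factor $d^{1/2}$ for each diagonal. For any numbering, $\Phi_{g(h)}$ is the composite of the $\Phi_{h_\Delta}$. By semisimplicity, $g$ is an isometric isomorphism onto $H$ from the sum, over colors of the diagonals, of the spaces $\bigotimes_\Delta H_\Delta$.

For a colored cell $B$, evaluating the dual graph on the sphere $\partial B$ gives a multilinear form $T_B$ on the spaces of its faces. Using the inner products, we also regard $T_B$ as a vector in their tensor product. For a tetrahedron, with any numbering of its vertices, we have
\begin{equation}\label{eq:tet}
T=\big(d(\la_{02})d(\la_{13})\big)^{-1/2}A,\qquad A(h)=\big(g(h_{012},h_{023}),\,g(h_{013},h_{123})\big).
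\end{equation}
Note that $\|A\|\le1$.

\begin{defn}
The \defterm{weight} $w(\la)$ of a coloring of $\Pc$ is $\prod_e d(\la_e)$, taken over the edges, times the contraction of $\bigotimes_BT_B$ along all faces.
\end{defn}

This is the usual weight, in the form given for cell decompositions in \cite{BK10}. Two cutting rules follow at once from the definitions. If a cell $B$ is split along a new face, then $T_B$ is the contraction of the tensors of the two pieces. If $B'$ is obtained from $B$ by splitting a face along a diagonal of color $\kappa$, then $T_B(g(h,h'),\dots)=d(\kappa)^{1/2}\,T_{B'}(h,h',\dots)$. As every face has two sides, we obtain the following.

\begin{lemma}\label{lem:cut}
If $\Pc'$ is a subdivision of $\Pc$, then $w_\Pc(\la)$ is the sum of $w_{\Pc'}(\la')$ over all extensions $\la'$ of $\la$. Only finitely many extensions have all their face spaces non-zero.
\end{lemma}

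\begin{lemma}\label{lem:int}
Every weight $w(\la)$ lies in $\Z((q))$.
\end{lemma}

\begin{proof}
Call a $\Z((q))$-lattice in an object of $\Cc$ \emph{good} if it is the sum of its weight spaces, is stable under divided powers, and is unimodular for the form. The global basis of $V_\la$ has Gram matrix in $1+q\operatorname{Mat}(\Z[q])$ by \cite{Kas91}, so it spans a good lattice $L_\la$. Tensor products and duals of good lattices are good.

If $\la$ is a maximal weight of a good lattice $L$, then $L_\la\ot L(\la)\to L$ is an isometric embedding of a unimodular lattice. It therefore splits off orthogonally, with good complement. By induction, the invariant vectors of $L$ form a unimodular lattice. Thus each face space has a unimodular lattice. The forms $T_B$ take values in $\Z((q))$ on these lattices, since evaluations and coevaluations are defined over that ring. Hence their contraction lies in $\Z((q))$ too.
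\end{proof}

\section{Shifts of intertwiners}\label{sec:shifts}

All estimates in this section are uniform in the highest weights involved.

\subsection{Weight estimates}
Let $\pr_\eta$ denote the projection of $V_\la\ot W$ onto $V_\la\ot W(\eta)$.

\begin{lemma}\label{lem:weights}
Let $\Phi\colon V_\nu\to V_\la\ot W$ be an intertwiner, and let $\xi$ be $\rho$ or a fundamental weight. Then
\[
\|\pr_\eta\Phi\|\le|q|^{(\xi,\,\eta+\la-\nu)}\|\Phi\|.
\]
Moreover $\|\langle\Phi\rangle\|=\|\Phi\|$, and $\Phi v_\nu\equiv v_\la\ot\langle\Phi\rangle$ if $\|\Phi\|\le1$.
\end{lemma}

\begin{proof}
We may assume that $\Phi$ is an isometry. The partial quantum trace of $\Phi\Phi^\dagger$ over $W$ is the scalar $d(\nu)/d(\la)$. Take $u\in V_\la$ with $(u,u)=1$, and an orthonormal weight basis $y_k$ of $W$. Then
\[
\sum_kq^{-2(\rho,\wt y_k)}\big(\Phi^\dagger(u\ot y_k),\Phi^\dagger(u\ot y_k)\big)=d(\nu)/d(\la).
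\]
The terms are non-negative, so each has absolute value at most $|q|^{-2(\rho,\nu-\la)}$. This proves the case $\xi=\rho$. It follows that all terms of $\Phi v_\nu$ but the leading one have norm less than one, which gives the last sentence.

Now let $\xi=\om_i$, and consider the norm
\[
\|y\|'=\max_\eta|q|^{-(\om_i,\,\eta+\la-\nu)}\|\pr_\eta y\|.
\]
We must show that $\|\Phi u\|'\le1$ whenever $\|u\|\le1$. For $u=v_\nu$ this follows from the first case, as $\eta+\la-\nu$ is then a sum of simple roots. By (K2) and descending induction on weights, it suffices to prove
\[
\|F_j^{(k)}y\|'\le\|y\|'
\]
for every weight vector $y\in V_\la\ot W$ with $E_jy=0$.

For $j\ne i$ the algebra $U_j$ preserves the grading by $(\om_i,\eta)$, so this is (K1). For $j=i$, decompose $V_\la$ and $W$ orthogonally into simple $U_i$-modules spanned by weight vectors. We may assume that $y$ lies in the tensor product of two such summands. There, $\|\cdot\|'$ rescales the component whose second factor has $U_i$-weight $n$ by $c\,|q_i|^{-n/2}$, for a constant $c$. Let $n_0$ be the value of $n$ on the leading term of $y$. Applying the first paragraph to $U_i$, we see that this term has norm $\|y\|$, and that the $n$-th component of $F_i^{(k)}y$ has norm at most $|q_i|^{(n-n_0)/2}\|y\|$. Hence $\|F_i^{(k)}y\|'\le c\,|q_i|^{-n_0/2}\|y\|\le\|y\|'$.
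\end{proof}

\begin{cor}\label{cor:ptolemy}
On $W\ot V_b\ot W'$, let $\Pi$ project to the $e$-isotypic part of the first two factors, and $\Pi'$ to the $f$-isotypic part of the last two. Then on the $\nu$-isotypic part of the whole product we have, for every $i$,
\[
\|\Pi'\Pi\|\le|q|^{-(\om_i,\,e+f-b-\nu)}.
\]
\end{cor}

\begin{proof}
It suffices to apply $\Pi'$ to a highest weight vector of weight $\nu$ in $\im\Pi$. In each of its components, the third factor has a weight $\eta\ge\nu-e$. Now $\Pi'$ is a sum of maps $1\ot\Phi\Phi^\dagger$, for isometries $\Phi\colon V_f\to V_b\ot W'$, and $\|\Phi^\dagger\pr_\eta\|\le|q|^{(\om_i,\eta+b-f)}$.
\end{proof}

\subsection{Shifts: stability and orthogonality}
For $\Phi\colon V_\nu\to V_\la\ot W$ and $\mu\in P_+$, put
\[
\Phi^{[\mu]}=(\iota^\dagger\ot1)(1_{V_\mu}\ot\Phi)\,\iota\colon V_{\mu+\nu}\to V_{\mu+\la}\ot W.
\]
This has the same leading coefficient as $\Phi$, and hence the same norm. We call intertwiners of this form \defterm{divisible by $\mu$}. By \eqref{eq:PRV}, a non-zero $\Phi$ is divisible by $n\om_i$ exactly when $n\le\la(i)$ and $E_i^{\la(i)-n+1}\langle\Phi\rangle=0$.

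\begin{lemma}\label{lem:cartan}
Let $\Phi_j\colon V_{\la_j}\to V_{\la_{j-1}}\ot W_j$, for $1\le j\le k$, have norm at most one and be divisible by $n\om_i$, where $n\ge0$. Let $\mu$ be a non-negative multiple of $\om_i$. Write $\Phi$ for the composite of the $\Phi_j$, and $\Phi'$ for that of the $\Phi_j^{[\mu]}$. Then
\[
(\iota\ot1)\Phi'=(1_{V_\mu}\ot\Phi)\,\iota+O(q^{n+1}),\qquad\text{and hence}\qquad\Phi'=\Phi^{[\mu]}+O(q^{n+1}).
\]
\end{lemma}

\begin{proof}
The first equation for general $k$ follows by iterating the case $k=1$, so let $\Phi\colon V_\nu\to V_\la\ot W$. We first note that
\begin{equation}\label{eq:small}
\|\iota^\dagger(v_\kappa\ot u)\|\le|q|^{(\kappa,\beta)}\|u\|\qquad\text{for }u\in V_{\la'}(\la'-\beta).
\end{equation}
Indeed, let $X$ be a polynomial in the $F_j$ of weight $-\beta$. The adjoint of $u\mapsto\iota^\dagger(v_\kappa\ot u)$ sends $Xv_{\kappa+\la'}$ to $q^{(\kappa,\beta)}Xv_{\la'}$. The map $Xv_{\kappa+\la'}\mapsto Xv_{\la'}$ has norm at most one, being the embedding into $V_{\la'}\ot V_\kappa$ followed by projection to $V_{\la'}\ot v_\kappa$.

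Now write $\Phi v_\nu=\sum y_\beta$, with $y_\beta\in V_\la(\la-\beta)\ot W$. We have $\Phi=\Psi^{[n\om_i]}$ for some $\Psi$. Lemma~\ref{lem:weights} for $\Psi$, together with \eqref{eq:small}, gives $\|y_\beta\|\le|q|^{(n\om_i+\rho,\beta)}$. The difference we must estimate is an intertwiner whose value on the highest vector is
\[
\sum_\beta\big((1-\iota\iota^\dagger)\ot1\big)(v_\mu\ot y_\beta).
\]
If $\beta$ involves $\alpha_i$, the term is $O(q^{n+1})$. If it does not, the term vanishes. Indeed, $U_j$ acts trivially on $v_\mu$ for $j\neq i$, so that $v_\mu\ot V_\la(\la-\beta)\subset\im\iota$.
\end{proof}

\begin{defn}
Let $v$ be a vertex of a colored polygon. The \defterm{shift} $S_v^\mu$ inserts a coevaluation of $V_\mu$ between the two sides at $v$, merges each of its legs with the neighboring side by $\iota^\dagger$, and multiplies by $q^{(\rho,\mu)}$. It adds $\mu$ to $\la_{vu}$ for both neighbors $u$ of $v$. Vectors in its image are \defterm{divisible by $\mu$ at $v$}.
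\end{defn}

Numbering the vertices so that $v=0$, and putting $\nu=\la_{0l}$, we have
\begin{equation}\label{eq:shift}
\Phi_{S_0^\mu h}=\big(\delta(\nu+\mu)/\delta(\nu)\big)^{1/2}\,\Phi_h^{[\mu]}.
\end{equation}
Thus shifts preserve norms, and $S_v^\mu S_v^{\mu'}=\pm S_v^{\mu+\mu'}$. An isometry onto a Cartan component is unique up to sign, so shifts at different vertices commute up to sign. Whenever several polygons share an edge, we use the same isometry along it for all of them. The signs then cancel in every closed network.

\begin{prop}\label{prop:stable}
Consider two colored triangulations of a colored polygon, with families $h$, $h'$ of vectors of norm at most one. Suppose that the vectors of all triangles at $v$ are divisible by $n\om_i$ at $v$. Let $S=S_v^{k\om_i}$, acting on each of these vectors. Then
\[
g(Sh)=Sg(h)+O(q^{n+1}),\qquad \big(g(Sh),g(Sh')\big)=\big(g(h),g(h')\big)+O(q^{n+1}).
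\]
\end{prop}

\begin{proof}
Take $v=0$. Then $\Phi_{g(h)}$ is a composite as in Lemma~\ref{lem:cartan}, coming from the triangles at $v$, followed by a map of norm at most one on the factors $W_j$. By \eqref{eq:delta}, \eqref{eq:shift} and that lemma,
\[
(\iota\ot1)\Phi_{g(Sh)}=(1\ot\Phi_{g(h)})\,\iota+O(q^{n+1}).
\]
Applying $\iota^\dagger\ot1$ gives the first claim. Pairing with the same equation for $h'$ gives the second.
\end{proof}

\begin{lemma}\label{lem:orth}
Let $v,u$ be adjacent vertices of a colored polygon. If $h$ is divisible by $m\om_i$ at $v$, and $h'$ is divisible by $m'\om_i^*$ at $u$, then
\[
|(h,h')|\le|q|^{m+m'-\la_{vu}(i)}\|h\|\,\|h'\|.
\]
\end{lemma}

\begin{proof}
We may assume that the exponent is positive and that $\|h\|=\|h'\|=1$. Take $v=0$ and $u=l$, and put $\nu=\la_{0l}$, $\kappa=m'\om_i$. There are intertwiners $\Theta,\Psi$ of norm one with
\[
\Phi_hv_\nu=(\iota^\dagger\ot1)(v_{m\om_i}\ot\Theta v_{\nu-m\om_i}),\qquad \Phi_{h'}v_\nu=(1\ot\iota^\dagger)(\Psi v_{\nu-\kappa}\ot v_\kappa).
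\]
The two maps $\iota^\dagger$ act on different sides of the polygon. Put $y=(1\ot\iota)\Theta v_{\nu-m\om_i}$, which is a highest weight vector in a module of the form $W\ot V_\kappa$. Then $|(h,h')|$ is at most the norm of the component of $y$ in $W\ot v_\kappa$.

Decompose $W$ orthogonally into simple $U_i$-modules, and project $y$ to the product of one of them, of highest weight $a$, with $U_iv_\kappa$. The result is killed by $E_i$ and has $U_i$-weight $f=\nu(i)-m$. It vanishes unless $a+f\ge m'$. By Lemma~\ref{lem:weights} for $U_i$, its component along $v_\kappa$ therefore has norm at most $|q_i|^{(m'+a-f)/2}\le|q_i|^{m'-f}$, as required.
\end{proof}

\subsection{Shifts: a basis for the triangle}

\begin{prop}\label{prop:basis}
The spaces $H$, for all colorings of a triangle, have bases whose Gram matrices are $\equiv1$, and whose union $\Bc$ has the following property. There is a subset $\Bc^\circ\subset\Bc$ such that, up to signs, the map
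\[
P_+^3\times\Bc^\circ\to\Bc,\qquad(\mu_0,\mu_1,\mu_2,s^\circ)\mapsto S_0^{\mu_0}S_1^{\mu_1}S_2^{\mu_2}s^\circ
\]
is well defined and bijective.
\end{prop}

\begin{proof}
Identify $H$ with $\Hom(V_e,V_a\ot V_b)$, where $a=\la_{01}$, $b=\la_{12}$ and $e=\la_{02}$. By Lemma~\ref{lem:weights} and the tensor product rule, leading coefficients give the reduction of $H$ the orthonormal basis
\begin{equation}\label{eq:crystal}
\{y\in B(b):\wt y=e-a,\ \eps_i(y)\le a(i)\text{ for all }i\}.
\end{equation}
Let $u_\mu$ and $u_\mu^-$ be the highest and lowest elements of $B(\mu)$. The vector inserted by $S_1^\mu$ is an invariant vector of $V_{\mu^*}\ot V_\mu$ with square length $\delta(\mu)$, so it reduces to $\pm u_{\mu^*}\ot u_\mu^-$. Hence, up to sign, the three shifts reduce to
\[
S_0^\mu\colon y\mapsto y,\qquad S_1^\mu\colon y\mapsto\iota^\dagger(u_\mu^-\ot y),\qquad S_2^\mu\colon y\mapsto\iota^\dagger(y\ot u_{\mu^*}).
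\]
The reduction of $\iota^\dagger$ sends a crystal element to a crystal element or to zero. Zero cannot occur here, as shifts preserve norms. So the $S_v^{\om_i}$ induce commuting injections $\sigma_{v,i}$ of the disjoint union of the sets \eqref{eq:crystal}.

We claim that $\im\sigma\cap\im\sigma'=\im\sigma\sigma'$ for any two distinct such injections. This is equivalent to a statement about subspaces of the reductions, which does not depend on the numbering of the vertices. We may therefore assume $\sigma=\sigma_{0,i}$. An element $y$ lies in $\im\sigma_{0,i}$ exactly when $a(i)-\eps_i(y)\ge1$. The other injections do not change this number, since
\[
\eps_i(y\ot u_{\mu^*})=\eps_i(y),\qquad\eps_i(u_\mu^-\ot y)=\eps_i(y)+\mu^*(i),
\]
and $S_1^\mu$ adds $\mu^*$ to $a$. The claim follows. Equivalently, $\sigma'y\in\im\sigma$ implies $y\in\im\sigma$.

Call an element primitive if it lies in the image of no $\sigma_{v,i}$. By induction on the colors, every element is a monomial in the $\sigma_{v,i}$ applied to a primitive one. Given two such expressions, cancel their common factors. If some $\sigma$ remained on one side, the claim would put the primitive element of the other side in $\im\sigma$. So the expression is unique. Now let $\Bc^\circ$ consist of lifts of the primitive elements, and let $\Bc$ consist of their shifts.
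\end{proof}

We fix such bases, choosing the lift $1$ when all colors vanish. For $s\in\Bc$, we call the $\mu_v(s)$ its \defterm{corner weights} and $s^\circ$ its \defterm{core}. If $\la^\circ(s)$ is the coloring of the core, then
\begin{equation}\label{eq:core}
\la_{uv}=\mu_u(s)+\la_{uv}^\circ(s)+\mu_v(s)^*.
\end{equation}
The vectors divisible by $\mu$ at $v$ are spanned by those $s$ for which $\mu_v(s)-\mu$ is dominant. In these bases, the norm of a vector or tensor is the largest absolute value of a coefficient.

\section{Localization on the tetrahedron}\label{sec:tet}

Attach positive rational numbers $\theta_1,\theta_2,\theta_3$ with sum $1$ to the three pairs of opposite edges of a tetrahedron. For a coloring $\la$, let $\ell_k=(\rho,\la_e+\la_{e'})$, where $e,e'$ is the $k$-th pair. We normalize the $6j$-symbol and expand it in our bases:
\[
\widehat T=q^{-\sum\theta_k\ell_k}\,T=\sum_st(s)\;s_{012}\ot s_{013}\ot s_{023}\ot s_{123}.
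\]
Say that $s$ is \defterm{$R$-peripheral} if all coordinates of the colors of its four cores are at most $R$, and at each vertex the three corner weights differ by at most $R$ in each coordinate. A shift at $v$ acts on $s$ through the three faces at $v$.

\begin{theorem}\label{thm:loc}
We have $|t(s)|\le1$. For each integer $C>0$ there is a constant $R$, depending only on $C$, $\theta$ and $\g$, such that the following hold for all colorings.
\begin{enumerate}
\item If $|t(s)|>|q|^C$, then $s$ is $R$-peripheral.
\item If $|t(s)|=1$, then $s$ is $0$-peripheral.
\item We always have $t(S_v^{\om_i}s)\equiv t(s)$. If the three corner weights at $v$ have $i$-th coordinate at least $R$, then $t(S_v^{\om_i}s)=t(s)+O(q^C)$.
\end{enumerate}
\end{theorem}

For a numbering of the vertices, put
\[
a=\la_{01},\quad b=\la_{12},\quad c=\la_{23},\quad e=\la_{02},\quad f=\la_{13},\quad\nu=\la_{03},\quad\gamma=e+f-b-\nu.
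\]
By \eqref{eq:tet},
\begin{equation}\label{eq:That}
\widehat T=q^{(\rho,e+f)-\sum\theta_k\ell_k}\,\big(\delta(e)\delta(f)\big)^{-1/2}A.
\end{equation}
Choosing the numbering with $(\rho,e+f)$ maximal, we find
\begin{equation}\label{eq:angle}
\|\widehat T\|\le|q|^{(\min\theta_k)(\max\ell_k-\min\ell_k)}\le1.
\end{equation}
This controls only the three numbers $\ell_k$. The rest of the section shows that it forces control of all the colors and all the face vectors. We write $O(1)$ for quantities bounded in terms of $C$, $\theta$ and $\g$.

\subsection{Support}

\begin{proof}[Proof of Theorem~\ref{thm:loc}(1)]
Let $|t(s)|>|q|^C$, and fix any numbering. By \eqref{eq:angle} the $\ell_k$ differ by $O(1)$, so $(\rho,\gamma)=O(1)$. By \eqref{eq:That}, there is an integer $C'=O(1)$ such that the coefficient of $s$ in $A$ has absolute value greater than $|q|^{C'}$. We shall deduce that, for each $i$,
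\begin{equation}\label{eq:key}
\mu_2(s_{012})^*(i)+\mu_1(s_{123})(i)\ge b(i)-O(1).
\end{equation}

\emph{Step 1: paths.} Embed $V_a\subset Y_k\ot\cdots\ot Y_1$ and $V_c\subset Y'_1\ot\cdots\ot Y'_l$ isometrically into products of fundamental modules. Then $A$ is computed by inner products in
\[
\Hom\big(V_\nu,\;Y_k\ot\cdots\ot Y_1\ot V_b\ot Y_1'\ot\cdots\ot Y'_l\big).
\]
For each point $(j,j')$ of the grid $[0,k]\times[0,l]$ and each $\kappa\in P_+$, let $\Pi_{j,j'}^\kappa$ project to the $\kappa$-isotypic part of the factors from $Y_j$ to $Y'_{j'}$. Projections at comparable points of the grid commute.

For sequences of dominant weights $\pi=(\pi_0=b,\dots,\pi_k=e)$ and $\pi'=(\pi'_0=b,\dots,\pi'_l=f)$, put
\[
\Pi_\pi=\prod_j\Pi_{j,0}^{\pi_j},\qquad\Pi'_{\pi'}=\prod_{j'}\Pi_{0,j'}^{\pi'_{j'}}.
\]
Then $A=\sum A_{\pi,\pi'}$, where
\[
A_{\pi,\pi'}(h)=\big(\Pi_\pi\, g(h_{012},h_{023}),\;\Pi'_{\pi'}\,g(h_{013},h_{123})\big).
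\]
We may discard the pairs for which $\Pi_\pi\Pi'_{\pi'}=O(q^{C'})$.

\emph{Step 2: the minima of the paths.} For a remaining pair, set $m=\min_j\pi_j(i)$ and $m'=\min_{j'}\pi'_{j'}(i)$. We claim that
\begin{equation}\label{eq:min}
m+m'\ge b(i)-O(1).
\end{equation}
Fix $j,j'$ attaining the minima, and start from the chain
\[
(0,0)\le(j,0)\le(k,0)\le(k,j')\le(k,l).
\]
Make the four successive replacements
\[
(k,0)\rightsquigarrow(j,j'),\qquad(k,j')\rightsquigarrow(j,l),\qquad(j,0)\rightsquigarrow(0,j'),\qquad(j,j')\rightsquigarrow(0,l).
\]
Each moves the chain across one of the four rectangles into which $(j,j')$ divides the grid. Degenerate rectangles are allowed. For each of the five chains, the joint isotypic projections sum to the identity. Inserting these five sums between $\Pi_\pi$ and $\Pi'_{\pi'}$, we find a term of norm greater than $|q|^{C'}$.

Every point belongs to consecutive chains only, so this term assigns one weight to each of the nine points. These weights agree with $\pi$ and $\pi'$ on the axes, and the weight at $(k,l)$ is $\nu$. For each rectangle, let $\gamma'$ be the sum of the weights at its two intermediate corners, minus the weights at its least and greatest corners. Corollary~\ref{cor:ptolemy}, applied to the projections of two consecutive chains, gives $(\om_r,\gamma')>-C'$ for every fundamental weight $\om_r$.

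The four vectors $\gamma'$ sum to $\gamma$. So the numbers $(\om_r,\gamma')$, taken over all $r$ and all four rectangles, are bounded below and sum to $(\rho,\gamma)=O(1)$. Hence every $\gamma'$ is $O(1)$. For the rectangle at the origin, this says that $\pi_j+\pi'_{j'}-b$ is within $O(1)$ of the dominant weight at $(j,j')$. This proves \eqref{eq:min}.

\emph{Step 3: from minima to divisibility.} Let $J'$ be the isometric embedding of $H_{123}$ into $\Hom(V_f,V_b\ot Y'_1\ot\cdots\ot Y'_l)$. The image of $\Pi'_{\pi'}$ in the latter space has an orthonormal basis consisting of composites of isometries
\[
\Phi_{j'}\colon V_{\pi'_{j'}}\to V_{\pi'_{j'-1}}\ot Y'_{j'}.
\]
Choose $n_0$ so that $E_i^{n_0+1}$ kills all fundamental modules, and suppose $m'\ge n_0+C'$. By \eqref{eq:PRV}, each $\Phi_{j'}$ is divisible by $(m'-n_0)\om_i$. So $\Phi_{j'}=\Psi_{j'}^{[\mu]}$, where $\mu=(m'-n_0-C')\om_i$ and $\Psi_{j'}$ is divisible by $C'\om_i$. By Lemma~\ref{lem:cartan}, the composite is divisible by $\mu$ up to $O(q^{C'})$. The map $J'^\dagger$ acts only on the factors $Y'_{j'}$, and so preserves divisibility.

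Thus, up to $O(q^{C'})$, the map $J'^\dagger\Pi'_{\pi'}$ takes values in the span of the basis vectors with $\mu_1(i)\ge m'-n_0-C'$. This is trivially true also when $m'<n_0+C'$. The same argument applies to the embedding $J$ of $H_{012}$, after reversing tensor products by passing to duals. Up to $O(q^{C'})$, the map $J^\dagger\Pi_\pi$ takes values in the span of the basis vectors with $\mu_2^*(i)\ge m-n_0-C'$.

The vector $A_{\pi,\pi'}$ is obtained by applying $J^\dagger\Pi_\pi$ and $J'^\dagger\Pi'_{\pi'}$ to two legs of a tensor of norm at most one. For some remaining pair, its coefficient of $s$ exceeds $|q|^{C'}$ in absolute value. Therefore \eqref{eq:min} implies \eqref{eq:key}.

\emph{Step 4: symmetry.} Exchanging the vertices $0$ and $3$ in \eqref{eq:key} gives
\[
\mu_2(s_{123})^*(i)+\mu_1(s_{012})(i)\ge b(i)-O(1).
\]
By \eqref{eq:core}, the two inequalities read
\begin{align*}
\mu_1(s_{123})(i)-\mu_1(s_{012})(i)&\ge\la^\circ_{12}(s_{012})(i)-O(1),\\
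\mu_1(s_{012})(i)-\mu_1(s_{123})(i)&\ge\la^\circ_{12}(s_{123})(i)-O(1).
\end{align*}
The core colors are dominant. So both of them, and the difference of the two corner weights, are $O(1)$. The numbering was arbitrary, so $s$ is $O(1)$-peripheral.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:loc}(2)]
Suppose $\|\widehat T\|=1$. By \eqref{eq:angle} the $\ell_k$ are equal. For any numbering we then have $\widehat T\equiv A$ and $(\rho,\gamma)=0$. Corollary~\ref{cor:ptolemy} gives $(\om_r,\gamma)\ge0$ for all $r$, whence $\gamma=0$.

We compute the reduction of $A$ in the bases \eqref{eq:crystal}. Let $y_1\in B(b)$, $y_2\in B(c)$, $y_3\in B(f)$ and $y'\in B(c)$ label the faces $012$, $023$, $013$ and $123$. The coefficient is zero unless $y_1\ot y_2$ is the image of $y_3$ in the component of $B(b)\ot B(c)$ with highest element $u_b\ot y'$. Since $\wt y_2=\nu-e=f-b=\wt y'$, the operators $\tilde f_j$ leading from $u_b\ot y'$ to $y_1\ot y_2$ all act on the first factor.

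Put $\kappa=\sum_j\eps_j(y')\om_j$. Then each of these operators is applied to an element of $B(b)$ with $\varphi_j>\kappa(j)$. In $B(b)\subset B(b-\kappa)\ot B(\kappa)$ we have $\varphi_j(y\ot u_\kappa)=\varphi_j(y)+\kappa(j)$. By induction along the sequence of operators, $y_1$ has the form $y\ot u_\kappa$. Hence $y_1$ is divisible by $\kappa^*$ at the vertex $2$, while $y'$ is divisible by $b-\kappa$ at the vertex $1$. So if $|t(s)|=1$, then \eqref{eq:key} holds with no error term, and Step 4 shows that $s$ is $0$-peripheral.
\end{proof}

\subsection{Stability}

\begin{proof}[Proof of Theorem~\ref{thm:loc}(3)]
Write $S=S_v^{\om_i}$, and use \eqref{eq:That} with $(\rho,e+f)$ maximal. The shift adds $(\rho,\om_i)$ to each $\ell_k$, so it does not change the power of $q$, which has absolute value at most one. By \eqref{eq:delta} and Proposition~\ref{prop:stable}, the values of the multilinear form $\widehat T$ satisfy
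\begin{equation}\label{eq:values}
\widehat T(Ss')=\widehat T(s')+O(q^{n+1})
\end{equation}
whenever the three corner weights of $s'$ at $v$ have $i$-th coordinate at least $n$. The Gram matrices are $\equiv1$, so $t(s)\equiv\widehat T(s)$. The case $n=0$ gives the first claim.

For the second claim we must pass from values to coefficients. Let $R_0$ be the constant of part (1), and call a basis vector \emph{small} if its core colors have coordinates at most $R_0$. If a member of $s$ is not small, then $t(s)$ and $t(Ss)$ are both $O(q^C)$. Otherwise, let $G_\Delta$ be the Gram matrix of the small basis vectors of the face $\Delta$. By part (1),
\begin{equation}\label{eq:gram}
t(s)=\sum_{s'\text{ small}}\widehat T(s')\prod_\Delta G_\Delta^{-1}(s_\Delta,s'_\Delta)+O(q^C),\qquad G_\Delta^{-1}=\sum_{k<DC}(1-G_\Delta)^k+O(q^C).
\end{equation}
If $y,y'$ are small basis vectors with the same colors, Lemma~\ref{lem:orth} and \eqref{eq:core} give
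\[
|(y,y')|\le|q|^{\mu_v(y)(i)-\mu_v(y')(i)-R_0}.
\]
Modulo $O(q^C)$, then, \eqref{eq:gram} is a sum over chains of small basis vectors, one starting from each $s_\Delta$. Each chain has fewer than $DC$ steps, and each step changes $\mu_v(i)$ by at most $C+R_0$.

Take $R\ge C+DC(C+R_0)$. For the faces at $v$, all members of these chains have $\mu_v(i)\ge C$. So $S$ is a bijection from the chains for $s$ to those for $Ss$. By Proposition~\ref{prop:stable} and \eqref{eq:values}, it changes each factor by $O(q^C)$. All factors have absolute value at most one, and the claim follows.
\end{proof}

\section{Convergence via gluing}\label{sec:gluing}

\subsection{States}
Let $\Pc$ be angled. In each cell choose a vertex, and triangulate the faces, using the diagonals from that vertex in the faces which contain it. Coning from the vertex divides the cell into ideal tetrahedra of positive volume. This division is achieved by the two cutting moves: one repeatedly cuts along the cone over an edge path, and divides the new face by its diagonals from the apex. The two sides of a face of $\Pc$ may receive different triangulations, and we count their diagonals separately.

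Put $n_e=\frac12$ for the diagonals of the faces of $\Pc$. Put $n_e=1$ for the edges of $\Pc$ and for the edges interior to a cell. Dividing dihedral angles by $\pi$, we obtain positive numbers $\theta_1,\theta_2,\theta_3$ with sum $1$ for each tetrahedron, whose total at any edge $e$ is $2n_e$. These conditions are linear over $\mathbb Q$, so we may replace the $\theta$'s by rational ones.

A \defterm{wall} is a face of $\Pc$ or a triangle interior to a cell. It is a polygon with a triangulation on each of its two sides. A \defterm{state} $s$ consists of a color for every edge, old or new, and a basis vector for each face of each tetrahedron. Write $\la(s)$ for the induced coloring of $\Pc$, and $s_W^\pm$ for the families of vectors on the two sides of a wall $W$. The cutting rules give
\begin{equation}\label{eq:states}
w(\la)=\sum_{\la(s)=\la}z(s),\qquad z(s)=\prod_e\delta(\la_e)^{n_e}\prod_{\text{tetrahedra}}t(s)\prod_W\big(g(s_W^+),g(s_W^-)\big).
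\end{equation}
Here the angle conditions have been used to distribute the powers of $q$ in $\prod_e d(\la_e)^{n_e}$ among the tetrahedra. The sum is finite, and every factor of $z(s)$ has absolute value at most one. Each basis vector occurs in exactly two factors, so $z(s)$ does not depend on their signs.

The monoid $P_+^\Kc$ acts on states, by applying $S_v^{\mu_p}$ at every corner $v$ belonging to the cusp $p$. We have $\la(\mu\cdot s)=\la(s)+\partial\mu$. Call a state \defterm{reduced} if, for each $p$ and $i$, some corner weight at $p$ has vanishing $i$-th coordinate. By Proposition~\ref{prop:basis}, every state is uniquely of the form $\mu\cdot s$ with $s$ reduced. We denote by $\emptyset$ the state whose colors all vanish.

\begin{prop}\label{prop:global}
Let $C$ be a positive integer.
\begin{enumerate}
\item For all but finitely many reduced states $s$, we have $z(\mu\cdot s)=O(q^C)$ for every $\mu$.
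\item There is a constant $R$ such that $z((\mu+\om_{p,i})\cdot s)=z(\mu\cdot s)+O(q^C)$ for every state $s$, whenever $\mu_p(i)\ge R$.
\item We have $z(\mu\cdot\emptyset)\equiv1$, and $z(s)\equiv0$ for all other states.
\end{enumerate}
\end{prop}

\begin{proof}
In this proof $O(1)$ may also depend on $\Pc$. For (1), suppose $|z(s)|>|q|^C$, so that the same holds for each of its factors. By Theorem~\ref{thm:loc}(1) all cores are bounded, and the corner weights at any one vertex of a tetrahedron agree up to $O(1)$. We show that they also agree across walls.

Let $W$ be a wall. Suppose that on each side, the corner weights at each vertex $v$ are within $O(1)$ of a single weight $\mu_v^\pm$. Let $u$ be adjacent to $v$. By \eqref{eq:core},
\[
(\mu_u^-)^*(i)=\la_{vu}(i)-\mu_v^-(i)+O(1).
\]
We apply the first part of Proposition~\ref{prop:stable} with $n=C$. Up to $O(q^C)$, the vector $g(s_W^+)$ is divisible at $v$ by some $m\om_i$ with $m\ge\mu_v^+(i)-O(1)$. Likewise $g(s_W^-)$ is divisible at $u$ by some $m'\om_i^*$ with $m'\ge(\mu_u^-)^*(i)-O(1)$. Their inner product exceeds $|q|^C$ in absolute value, so Lemma~\ref{lem:orth} gives $\mu_v^+(i)-\mu_v^-(i)\le O(1)$. By symmetry, $\mu_v^+-\mu_v^-=O(1)$.

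The supposition is trivially true for a triangle interior to a cell. The tetrahedra of a cell at a vertex $v$ are connected through such triangles, so it then holds for every wall. The link of a cusp is connected, so all corner weights at one cusp agree up to $O(1)$. The reduced state underlying $s$ thus has bounded cores and bounded corner weights. There are finitely many such states.

For (2), we shift at one vertex at a time. The three kinds of factors in \eqref{eq:states} are then stable by \eqref{eq:delta}, Theorem~\ref{thm:loc}(3) and Proposition~\ref{prop:stable}, respectively.

For (3), the same three results show that shifts never change $z$ in the reduction, and $z(\emptyset)=1$. Conversely, let $|z(s)|=1$. We repeat the proof of (1), using Theorem~\ref{thm:loc}(2), and Proposition~\ref{prop:stable} with $n=0$. All the terms $O(1)$ are now zero. So the cores are trivial, and the corner weights are constant on each cusp. This means that $s=\mu\cdot\emptyset$.
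\end{proof}

\subsection{Summation}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By \eqref{eq:states} we have $|w(\la)|\le1$, so $w(\la)\in\Z[[q]]$ by Lemma~\ref{lem:int}. Since $\mu+\mu^*\in Q$ for every weight $\mu$, each coloring $\partial\mu$ is a coboundary modulo $Q$. Hence
\[
Z_\alpha(\Pc)=\sum_{\substack{s\text{ reduced}\\ [\la(s)]=\alpha}}x^{\la(s)}\sum_{\mu\in P_+^\Kc}z(\mu\cdot s)\,x^{\partial\mu}.
\]
Work modulo $O(q^C)$. By Proposition~\ref{prop:global}(1), the outer sum is finite. By part (2), $z(\mu\cdot s)$ depends only on the numbers $\min(\mu_p(i),R)$. So, in independent variables $y_{p,i}$, the series
\[
\prod_{p,i}(1-y_{p,i})\sum_\mu z(\mu\cdot s)\,y^\mu
\]
is a polynomial. By telescoping, its value at $y=1$ is the common value of $z(\mu\cdot s)$ when all coordinates of $\mu$ are at least $R$. Substituting $y_{p,i}=x^{\partial\om_{p,i}}$ proves part (1), and yields the convergent expansion
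\begin{equation}\label{eq:index}
I_\g(\Pc,\alpha)=\sum_{\substack{s\text{ reduced}\\ [\la(s)]=\alpha}}\ \lim_{\mu\to\infty}z(\mu\cdot s),
\end{equation}
where all coordinates of $\mu$ tend to infinity. Part (2) now follows from Proposition~\ref{prop:global}(3).
\end{proof}

The angles and the bases enter only the proof: the series $N_\alpha(\Pc)$ is defined without them.

\subsection{Topological invariance}

\begin{proof}[Proof of Theorem~\ref{thm:inv}(1) and (2)]
Let $\Pc'$ be an angled subdivision of $\Pc$, which need not itself be angled. By Lemma~\ref{lem:cut}, setting the variables of the new edges equal to one takes $Z_\alpha(\Pc')$ to $Z_\alpha(\Pc)$, and involves only finite sums. This specialization commutes with multiplication by polynomials, and takes each $x^{\partial\om_{p,i}}$ for $\Pc'$ to the corresponding monomial for $\Pc$. It therefore takes $N_\alpha(\Pc')$ to $N_\alpha(\Pc)$. So $N_\alpha(\Pc)$ has polynomial coefficients, and $I_\g(\Pc',\alpha)=N_\alpha(\Pc)|_{x=1}$ depends only on $\Pc$. The two triangulations in a 2--3 move both subdivide the decomposition in which the bipyramid is a single cell. This proves (1).

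The Epstein--Penner decomposition, taken with cusp neighborhoods of equal volume, is preserved by isometries. By Mostow--Prasad rigidity, a homeomorphism of cusped hyperbolic manifolds is homotopic to an isometry. The two maps act in the same way on $H^1(\widehat M;P/Q)$, which embeds in $H^1(M;P/Q)$. Finally, the weights do not depend on the orientation, since reversing it replaces each network by its adjoint. This proves (2).
\end{proof}

\section{Examples}\label{sec:examples}

\subsection{The case $\fsl_2$}
We prove Theorem~\ref{thm:inv}(3), following \cite{FKB08,GV20}. Let $\Tc$ be an angled triangulation with edge set $E$. The non-zero face spaces are lines, so states are just admissible colorings. The reduced states of class zero correspond to the classes of integer spin vectors $j\in\Z^E$, with colors $2j_e\om_1$, modulo the lattice $\Gamma=\{j:2j\in\partial\Z^\Kc\}$. We compute the limits in \eqref{eq:index} along integer spins.

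Put $\sq=q^2$ and $(\sq)_n=\prod_{k=1}^n(1-\sq^k)$, with $1/(\sq)_n=0$ for $n<0$. In a tetrahedron, let $a,b,c$ be the sums of spins on pairs of opposite edges. Put $\Sigma=a+b+c$, and let $\tau_\Delta$ be the sum of the spins around a face $\Delta$. By Racah's formula, $w$ is the product of the numbers $[2j_e+1]$ and, for each tetrahedron, the factor
\[
\prod_\Delta\Bigg(\frac{\prod_{e\subset\Delta}[\tau_\Delta-2j_e]!}{[\tau_\Delta+1]!}\Bigg)^{1/2}\sum_n\frac{(-1)^n\,[\Sigma-n+1]!}{[n-a]!\,[n-b]!\,[n-c]!\,\prod_\Delta[\Sigma-n-\tau_\Delta]!}.
\]
The signs of the theta networks have been absorbed here. Substitute $[n]!=q^{-n(n-1)/2}(\sq)_n/(1-\sq)^n$. As boundary tori are added, each $(\sq)_n$ of growing index tends to $(\sq)_\infty$. In the limit we may thus replace $[2j_e+1]$ by $\sq^{-j_e}/(1-\sq)$, and the factor above by $(1-\sq)J(-a,-b,-c)$, where
\[
J(a,b,c)=(\sq)_\infty\sum_n\frac{(-1)^n\,\sq^{\,n(3n+1)/2+n(a+b+c)+(ab+bc+ca)/2}}{(\sq)_{n+a}(\sq)_{n+b}(\sq)_{n+c}}.
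\]
There are as many edges as tetrahedra, so the factors $1-\sq$ cancel. With $k=-j$ we obtain
\begin{equation}\label{eq:3d}
I_{\fsl_2}(\Tc,0)=\sum_{k\in\Z^E/\Gamma}\sq^{\sum_ek_e}\prod_{\text{tetrahedra}}J\big(a(k),b(k),c(k)\big).
\end{equation}
It remains to recognize $J$. Expand $(\sq)_\infty/(\sq)_{n+c}$ by Euler's identity, with summation index $m-n$. Then sum over $n$ using the $q$-Vandermonde identity
\[
\sum_n\frac{\sq^{(n+a)(n+b)}}{(\sq)_{n+a}(\sq)_{n+b}(\sq)_{m-n}}=\frac1{(\sq)_{m+a}(\sq)_{m+b}}.
\]
This gives $J(a,b,c)=(-\sq^{1/2})^{-b}I_\Delta(b-c,a-b)$, where
\[
I_\Delta(m,e)=\sum_n\frac{(-1)^n\,\sq^{\,n(n+1)/2-(n+e/2)m}}{(\sq)_n(\sq)_{n+e}}
\]
is the tetrahedron index. Hence \eqref{eq:3d} is the formula of \cite{GHRS15} for the 3D index at the trivial peripheral class. \qed

\subsection{The case $\fsl_3$}
Let $\Pc$ be an angled decomposition of a manifold with one cusp. Since $\om_1^*=\om_2$, both $\partial\om_1$ and $\partial\om_2$ are the constant coloring $\rho$. Write $X$ for its monomial. Proposition~\ref{prop:global}(3) gives
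\[
w(n\rho,\dots,n\rho)=n+1+O(q).
\]
In contrast with rank one, these weights have no limit as $n\to\infty$. The $n+1$ boundary tori with these edge colors are told apart only by vectors in the multiplicity spaces. Accordingly, Theorem~\ref{thm:main} removes a double pole:
\[
I_{\fsl_3}(\Pc,\alpha)=\Big((1-X)^2Z_\alpha(\Pc)\Big)\Big|_{x=1}.
\]

\end{document}
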